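\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{example}{Example}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\vfi}{{\varphi}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\inter}{int}

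\title[Slow expansion for holomorphic maps]{Slow expansion along
typical orbits of holomorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Lebesgue almost every precompact orbit of a holomorphic
map, in any dimension, either accumulates on an entire curve or has
derivatives of size at most $\exp(o(\sqrt n))$. In particular, no
holomorphic map of $\CC^k$ has a positive volume set of bounded orbits
with a positive Lyapunov exponent. Moreover, on a compact set without
entire curves, the growth of the derivative has Gaussian tails, and the
orbits with exponent at least $\lambda$ form a set of Hausdorff
codimension at least $c\lambda$.

This extends to several variables, with critical points allowed, a
theorem of Levin, Przytycki and Shen, and improves its rate $o(n)$
already for rational maps. On projective space we also show that a
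typical orbit with exponent $\lambda>0$ visits any given neighborhood of
an algebraic hypersurface with upper frequency at least $c\lambda^2$.

We give applications to H\'enon maps and to physical measures, and an
example showing that $o(\sqrt n)$ is the optimal rate for sequences of
maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

A basic question about a smooth map $f$ is whether its instability can be
observed, that is, whether it occurs on a set of initial conditions with
positive volume. Instability along the orbit of $x$ is measured by the
\emph{upper Lyapunov exponent}
\[
 \chi(x):=\limsup_{n\to\infty}\frac1n\log\|Df^n(x)\|.
\]
Observable statistics are described by \emph{physical measures}, the
invariant probabilities $\mu$ whose \emph{basin}
\[
 B(\mu):=\Big\{x:\ \frac1n\sum\nolimits_{j=0}^{n-1}\delta_{f^j(x)}
 \to\mu \text{ in the weak$^*$ topology}\Big\}
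\]
has positive Lebesgue measure. For real maps, $\chi>0$ holds on a positive
volume set in the basin of every nontrivial smooth hyperbolic attractor
\cite{BR}. In the other direction, Burguet \cite{Bu} on surfaces, and Ben
Ovadia and Burguet \cite{BB} in any dimension, showed that a $C^\infty$
diffeomorphism with $\Leb(\chi>0)>0$ has an invariant measure which is
smooth along disks contained in unstable manifolds.

Holomorphic maps behave differently. A polynomial Julia set may have
positive area \cite{BC,AL}, but Levin, Przytycki and Shen \cite{LPS}
proved that no point with $\chi(x)>0$ is a Lebesgue density point of it.
The same holds for rational maps with nowhere dense Julia set. Their
argument pulls back disks with bounded degree. This tool is lost in
several variables, where the critical set is a hypersurface and expansion
coexists with contraction. There, zero volume has been obtained under
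hyperbolicity assumptions: for the forward Julia set of a H\'enon map, it
is known in the hyperbolic case \cite{BR,BS} and, by Lyubich and Peters
\cite{LP}, for substantially dissipative maps with a dominated splitting.

This leaves two questions. \emph{Can a holomorphic map of $\CC^k$ have a
positive volume set of bounded orbits with a positive exponent? If not,
how fast can the derivative grow on such a set?} We know of no previous
answer to the first for general maps with $k\ge2$, nor to the second in any
dimension.

Here we answer the first question in the negative, and we bound the
growth by $\exp(o(\sqrt n))$. We do not assume invertibility, domination or
any control of the recurrence to the critical set, and the map need not be
algebraic. On an arbitrary complex manifold, the only obstruction to this
bound is an entire curve in the limit set of the orbit.

\subsection{Statements of the results}

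Let $X$ be a connected complex manifold of dimension $k\ge1$ with a
Hermitian metric, distance $d$ and volume $\Leb$. Let $f:\Omega\to X$ be a
holomorphic map on an open subset $\Omega$ of $X$.

\subsubsection{Preliminary definitions}

The orbit of $x$ is \emph{precompact} if $f^n(x)$ is defined for all
$n\ge0$ and these points lie in a compact subset of $\Omega$. We then write
$\omega(x)$ for its set of accumulation points.

A set \emph{contains an entire curve} if it contains the image of a
nonconstant holomorphic map $\CC\to X$. By Liouville's Theorem, a compact
subset of $\CC^k$ or of a Stein manifold contains no entire curve. The same
is true of a compact subset of $\PP^k$ disjoint from an algebraic
hypersurface, because the complement of the hypersurface is affine.

\subsubsection{Slow expansion}

We say that $x$ is \emph{slowly expanding} if
\begin{equation}\label{eq:slow}
 \limsup_{n\to\infty}\frac1{\sqrt n}\log\|Df^n(x)\|\le0 .
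\end{equation}
This implies $\chi(x)\le0$. For precompact orbits it does not depend on
the metric.

\begin{maintheorem}\label{mthm:slow}
For Lebesgue almost every $x$ with precompact orbit, either $x$ is slowly
expanding or $\omega(x)$ contains an entire curve.
\end{maintheorem}

The remarks on entire curves above give at once the following.

\begin{maincorollary}\label{mcor:affine}
\begin{enumerate}
\item If $f:\CC^k\to\CC^k$ is holomorphic, then Lebesgue almost every point
with bounded orbit is slowly expanding.
\item If $f:\PP^k\to\PP^k$ is holomorphic, then for Lebesgue almost every
$x$, either $x$ is slowly expanding or $\omega(x)$ meets every algebraic
hypersurface. For $k=1$ the second alternative says that the orbit is
dense.
\end{enumerate}
\end{maincorollary}

\begin{example}[Both alternatives occur]
The points of a Siegel disk are slowly expanding. For a Latt\`es map of
$\PP^1$, almost every point has a dense orbit and a positive exponent; see
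\cite{Mi}.
\end{example}

\subsection{Large deviations and Hausdorff dimension}

On compact sets without entire curves we also have finite time estimates,
and we can bound the size of the expanding set.

\begin{maintheorem}\label{mthm:ld}
Let $\Lambda\subset\Omega$ be a compact set containing no entire curve.
There are $c,C>0$ such that
\begin{enumerate}
\item for all $n\ge1$ and $S\ge0$,
\[
 \Leb\{x: f^j(x)\in\Lambda\text{ for }0\le j\le n,\
 \log\|Df^n(x)\|\ge S\}\le Ce^{-cS^2/n};
\]
\item for every $\lambda>0$, the set
$\{x: f^j(x)\in\Lambda\text{ for all }j\ge0,\ \chi(x)\ge\lambda\}$
is empty or has Hausdorff dimension at most $2k-c\lambda$.
\end{enumerate}
\end{maintheorem}

\begin{example}[H\'enon maps]
Let $f$ be any complex H\'enon map and let $K^+$ be the set of points with
bounded forward orbit. Each such orbit eventually remains in a fixed
bidisk; see \cite{BS}. Hence almost every point of $K^+$ is slowly
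expanding, and $\{x\in K^+:\chi(x)\ge\lambda\}$, if not empty, has dimension
at most $4-c\lambda$, where $c>0$ depends only on $f$. Homoclinic
tangencies are allowed, and there is no condition on the Jacobian.
\end{example}

\subsection{Frequency of visits and physical measures}

Now let $X$ be compact and $\Omega=X$. For $O\subset X$ we consider the
upper frequency of visits
\[
 \bar\nu(x,O):=\limsup_{n\to\infty}\frac1n\#\{0\le j<n: f^j(x)\in O\}.
\]

\begin{maintheorem}\label{mthm:freq}
Let $f$ be a holomorphic self-map of a compact complex manifold $X$, and let
$O$ be an open set whose complement contains no entire curve. There is
$C>0$ such that
\[
 \chi(x)\le C\sqrt{\bar\nu(x,O)}\qquad\text{for Lebesgue almost every }x.
\]
\end{maintheorem}

Let $\omega^*(x)$ be the \emph{statistical limit set} of $x$, formed by the
points all of whose neighborhoods $O$ satisfy $\bar\nu(x,O)>0$. It is a
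compact subset of $\omega(x)$, and it equals $\supp\mu$ if $x\in B(\mu)$.

\begin{maincorollary}\label{mcor:phys}
Let $f$ be a holomorphic self-map of a compact complex manifold. For
Lebesgue almost every $x$ with $\chi(x)>0$, the set $\omega^*(x)$ contains
an entire curve. In particular, if $\mu$ is a physical measure and $\chi>0$
on a positive volume subset of $B(\mu)$, then $\supp\mu$ contains an entire
curve.
\end{maincorollary}

\begin{example}[Recurrence to the critical set]
Let $f$ be an endomorphism of $\PP^k$ of degree at least two and let $O$ be
any neighborhood of its critical hypersurface. By Theorem~\ref{mthm:freq},
almost every $x$ with $\chi(x)>0$ satisfies $\bar\nu(x,O)\ge c\,\chi(x)^2$,
with $c=c(f,O)>0$. Observable expansion therefore forces a definite
frequency of visits near the critical set.
\end{example}

\subsection{Optimality of the rate}

Our estimates are proved for compositions $g_n=f_n\circ\dots\circ f_1$ of
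different maps. For instance, if the $f_n:D(0,2)\to D(0,6)$ are
holomorphic, then $\log|g_n'(\zeta)|\le o(\sqrt n)$ for almost every $\zeta$
whose orbit stays in the closed unit disk; see
Proposition~\ref{pr:slice}. In this class the rate cannot be improved.

\begin{maintheorem}\label{mthm:sharp}
For every sequence of positive numbers $a_n=o(\sqrt n)$, there are
holomorphic maps $f_n:D(0,2)\to D(0,6)$ and a positive area set of points
$\zeta$ such that $|g_n(\zeta)|\le1$ for all $n\ge0$ and
\[
 \limsup_{n\to\infty}\frac{\log|g_n'(\zeta)|}{a_n}=+\infty .
\]
\end{maintheorem}

\subsection{Comments}

\subsubsection{Relation with earlier work}

For rational maps with nonempty Fatou set, the conclusion $\chi\le0$ in
Corollary~\ref{mcor:affine} is due to \cite{LPS}. The dimension of sets with
given exponent for rational maps is studied by Gelfert, Przytycki and Rams
\cite{GPR}. For invertible maps, the measures constructed in \cite{BB},
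together with Liouville's Theorem, offer another route to $\chi\le0$. That
work concerns diffeomorphisms and exponential growth, and so does not reach
critical points or the scale $\sqrt n$.

The measure estimates come from geometric function theory. Jones and
Makarov \cite{JM} used Marcinkiewicz integrals to compare harmonic measure
with area, and proved that the boundary of a simply connected H\"older
domain has codimension at least proportional to the H\"older exponent.
Koskela and Rohde \cite{KR} obtained such bounds from mean porosity.
Lemma~\ref{le:exp} is a variant of their estimates, proved by the duality
argument of Fefferman and Stein \cite{FS}. For polynomials in one variable,
the Green function relates our statements to those of \cite{JM} on harmonic
measure. The construction of Section~\ref{sec:squares} replaces the Green
function, and it applies to any holomorphic map in any dimension.

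\subsubsection{Idea of the proofs}

We restrict the iterates to a complex line and build plane domains
$V_0\supset V_1\supset\cdots$ on which they stay near a compact set without
entire curves. The Schwarz Lemma bounds the $n$th derivative at $t$ by a
constant over $\rho_n(t)=\dist(t,\partial V_n)$. We pass from $V_n$ to
$V_{n+1}$ by removing whole Whitney squares. Hence $\rho_n(t)$ can only
lose a small proportion $\epsilon$ of its value if a square of relative
size comparable to $\epsilon$, or larger, is removed near $t$. The removed
squares are disjoint, so we expect the sum of the numbers $\epsilon^2$ to
be bounded for typical $t$. The Cauchy--Schwarz inequality then suggests
the rate $\sqrt n$, and Lemma~\ref{le:exp} provides a rigorous substitute
for this count.

For the dimension bound, we select times at which the size of a dynamical
ball has decreased at a definite rate since every earlier time. This
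follows the pattern of the hyperbolic times of Pliss \cite{Pl} and Alves,
Bonatti and Viana \cite{ABV}, which also appear in \cite{LPS}.

\subsubsection{Conjectures and extensions}

We only prove upper bounds: we do not claim that the exponent is
nonnegative almost everywhere on the Julia set. Also,
Theorem~\ref{mthm:sharp} concerns sequences of maps, and we do not know
whether the rate is optimal for the iterates of one map. The scale
$\sqrt n$ does arise for the polynomial skew products of \cite{ABDPR},
where about $\sqrt n$ parabolic passages take place in $n$ iterates. This
suggests the following.

\begin{conjecture}
For every $\alpha<1/2$ there is a polynomial map of some $\CC^k$ such that
$\limsup_n n^{-\alpha}\log\|Df^n(x)\|>0$ on a positive volume set of points
with bounded orbit.
\end{conjecture}

\subsection{Organization of the text}

Section~\ref{sec:aux} collects the tools from complex and harmonic
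analysis. In Section~\ref{sec:squares} we construct the domains $V_n$ and
prove the estimates on a complex line. We deduce Theorems~\ref{mthm:slow}
and~\ref{mthm:ld} in Section~\ref{sec:leb}, and Theorem~\ref{mthm:freq} and
Corollary~\ref{mcor:phys} in Section~\ref{sec:freq}. The example for
Theorem~\ref{mthm:sharp} is built in Section~\ref{sec:example}.

\section{Auxiliary results}\label{sec:aux}

We write $|E|$ for the Euclidean measure of a subset $E$ of $\CC$ or
$\CC^k$. For a square $Q$ we write $\ell(Q)$ for its side and $3Q$ for the
concentric square of side $3\ell(Q)$. For a compact set $K\subset X$ we put
$K(s):=\{z: d(z,K)\le s\}$.

\subsection{A Schwarz Lemma away from entire curves}

We use Brody's reparametrization lemma \cite{Br} in the following form.
Suppose that holomorphic maps $\phi_j:D(0,1)\to X$ take values in a fixed
compact set and that $\|\phi_j'(0)\|\to\infty$. Then, after affine changes of
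variable, a subsequence converges locally uniformly on $\CC$ to a
nonconstant holomorphic map.

\begin{lemma}\label{le:brody}
Let $\Lambda\subset X$ be a compact set without entire curves. There are a
relatively compact open set $W\supset\Lambda$ and $A\ge1$ such that
\begin{equation}\label{eq:schwarz}
 \|\phi'(t)\|\le A/r\quad\text{for every holomorphic map }
 \phi:D(t,r)\to W .
\end{equation}
In particular, $W$ contains no entire curve.
\end{lemma}

\begin{proof}
By scaling, it is enough to consider the unit disk. If the statement fails,
there are holomorphic maps $\phi_j:D(0,1)\to\Lambda(1/j)$ with
$\|\phi_j'(0)\|>j$. Brody's lemma then gives an entire curve in $\Lambda$.
For the last assertion, let $r\to\infty$ in \eqref{eq:schwarz}.
\end{proof}

\begin{definition}\label{def:conf}
A \emph{confined sequence} consists of a nonempty compact set $K$, a number
$\eta>0$ such that $K(3\eta)$ is compact, an open set $U\supset K(3\eta)$, a
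relatively compact open set $W$ satisfying \eqref{eq:schwarz} for some
$A\ge1$, and holomorphic maps $f_n:U\to W$, $n\ge1$.
\end{definition}

\begin{remark}\label{rmk:conf}
Let $\Lambda\subset\Omega$ be compact and without entire curves, and take
$W$ and $A$ from Lemma~\ref{le:brody}. Put
\[
 K:=\Lambda\cap f^{-1}(\Lambda)\quad\text{and}\quad U:=f^{-1}(W).
\]
If $K\ne\emptyset$ and $\eta$ is small, the constant sequence $f_n=f|_U$ is
confined. We call it the sequence \emph{associated with} $\Lambda$. If
$f^j(x)\in\Lambda$ for $0\le j\le n$, then $f^j(x)\in K$ for $0\le j<n$. In
particular, Theorem~\ref{mthm:ld} is trivial when $K=\emptyset$.
\end{remark}

\subsection{Whitney squares}

Fix $0<\kappa\le1/4$. Given a bounded open set $V\subset\CC$, let
$\rho_V(t):=\dist(t,\CC\setminus V)$. Let $\cQ(V)$ be the family of maximal
closed dyadic squares $Q$ satisfying $\ell(Q)\le\kappa\min_Q\rho_V$. These
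squares cover $V$ and have disjoint interiors, and
\begin{equation}\label{eq:whitney}
 \ell(Q)/\kappa\le\rho_V(t)\le3\ell(Q)/\kappa
 \qquad\text{for all }t\in Q\in\cQ(V).
\end{equation}
Indeed, the parent of $Q$ contains a point where $\rho_V<2\ell(Q)/\kappa$,
and its diameter is less than $3\ell(Q)\le\ell(Q)/\kappa$. By
\eqref{eq:whitney}, the family $\cQ(V)$ is locally finite in $V$. If
$V'\subset V$, then each square of $\cQ(V')$ lies in a square of $\cQ(V)$.

\subsection{An exponential integrability estimate}

Let $\cR$ be a countable family of closed squares with disjoint interiors
and finite total area $a(\cR)$. For $\epsilon>0$ and $t\in\CC$ we define
\[
 \Psi_{\epsilon,\cR}(t):=\sum\frac{\ell(Q)}{\dist(t,Q)},
\]
where the sum runs over the $Q\in\cR$ with
$\ell(Q)\le\dist(t,Q)\le\ell(Q)/\epsilon$.

\begin{lemma}\label{le:exp}
There is an absolute constant $c_0\in(0,1]$ such that
\[
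 \int_\CC\big(e^{c_0\epsilon\Psi_{\epsilon,\cR}}-1\big)\le a(\cR)
 \qquad\text{for all $\epsilon>0$ and all $\cR$.}
\]
\end{lemma}

\begin{proof}
Write $\Psi=\Psi_{\epsilon,\cR}$, which vanishes if $\epsilon>1$. Let
$u\ge0$ be measurable and let $Mu$ be its Hardy--Littlewood maximal function
over centered disks.

Fix $Q\in\cR$ of side $\ell$ and a point $y\in Q$. For $i\ge0$, the set
where $2^i\ell\le\dist(t,Q)<2^{i+1}\ell$ lies in $D(y,2^{i+2}\ell)$, and on
this set the term of $\Psi$ given by $Q$ is at most $2^{-i}$. So the
integral of this term against $u$ is at most
\[
 \sum_{i\ge0,\ 2^i\le1/\epsilon}2^{-i}\,\pi\,4^{i+2}\ell^2\,Mu(y)
 \le\frac{32\pi}{\epsilon}\,\ell^2\,Mu(y).
\]
We average over $y\in Q$ and sum over $Q$. With $\Sigma:=\bigcup_{Q\in\cR}Q$
we get
\[
 \int\epsilon\Psi\,u\le32\pi\int_\Sigma Mu .
\]
Taking $u\equiv1$ bounds $\|\epsilon\Psi\|_1$. For an integer $p\ge2$ with
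conjugate exponent $q$, the maximal theorem \cite[Chap.~I]{St} gives
$\|Mu\|_q\le Cp\,\|u\|_q$ with an absolute constant $C$. By H\"older's
inequality and duality, there is an absolute constant $C_0\ge1$ such that
\[
 \|\epsilon\Psi\|_p\le C_0\,p\,a(\cR)^{1/p}\qquad\text{for all integers }p\ge1 .
\]
Set $c_0:=1/(2eC_0)$. Since $p^p\le e^pp!$, the integral in the statement is
at most $a(\cR)\sum_{p\ge1}2^{-p}$.
\end{proof}

\subsection{Slices}\label{sec:slices}

Let $\Delta\subset\CC$ be the closed dyadic square $[0,1]^2$. Let $h$ be a
holomorphic map from an open subset of $X$ to $X$. A \emph{small chart for
$h$} is a biholomorphism $\vfi$ from a neighborhood of $(3\Delta)^k$ onto an
open subset of the domain of $h$, such that $\|D(h\circ\vfi)\|\le1/2$.
Composing any chart with a contraction, we see that each point of the domain
of $h$ lies in $\vfi(\inter\Delta^k)$ for some small chart $\vfi$.

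A \emph{slice} of $h\circ\vfi$ is a map
\[
 g_0(t)=h\circ\vfi(z_1,\dots,z_{i-1},t,z_{i+1},\dots,z_k),
\]
where $1\le i\le k$ and the remaining coordinates are fixed in $\Delta$. For
$V_0=\inter3\Delta$ we have $\rho_{V_0}\le3/2$ everywhere and
$\rho_{V_0}\ge1$ on $\Delta$. In particular $\|g_0'\|\le1/\rho_{V_0}$ on
$V_0$.

\section{Holomorphic disks and removed squares}\label{sec:squares}

In this section we fix a confined sequence and a number
\begin{equation}\label{eq:kappa}
 0<\kappa\le\min\{1/4,\ \eta/(6A)\}.
\end{equation}
We also fix a bounded open set $V_0\subset\CC$ and a holomorphic map
$g_0:V_0\to X$ with $\|g_0'\|\le A/\rho_{V_0}$.

\subsection{Construction of the domains}\label{sec:domains}

We define open sets $V_m$ and holomorphic maps $g_m:V_m\to X$ so that, with
$\rho_m:=\rho_{V_m}$,
\begin{equation}\label{eq:der}
 \|g_m'(t)\|\le A/\rho_m(t)\qquad\text{for all }t\in V_m .
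\end{equation}
Given $V_m$ and $g_m$, we set
\[
 \cR_m:=\{Q\in\cQ(V_m): g_m(Q)\not\subset K(3\eta)\}
 \quad\text{and}\quad
 V_{m+1}:=V_m\setminus\bigcup_{Q\in\cR_m}Q .
\]
The set $V_{m+1}$ is open, by local finiteness, and may be empty. Each of
its points lies in a square of $\cQ(V_m)\setminus\cR_m$, so
$g_m(V_{m+1})\subset U$. Thus $g_{m+1}:=f_{m+1}\circ g_m$ maps $V_{m+1}$
holomorphically into $W$, and \eqref{eq:der} for $m+1$ follows from
\eqref{eq:schwarz}.

We call the elements of the families $\cR_m$ the \emph{removed squares}.
They have disjoint interiors, and those removed at different steps are
disjoint. Their total area is at most $|V_0|$.

For $n\ge0$, let $E_n$ be the set of $t\in V_0$ such that
$f_j\circ\dots\circ f_1\circ g_0(t)$ is defined and belongs to $K(2\eta)$ for
all $0\le j<n$. Thus $E_0=V_0$. We put $E_\infty:=\bigcap_nE_n$.

\begin{lemma}\label{le:far}
\begin{enumerate}
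\item Let $Q\in\cQ(V_m)$ and $Q^*:=\{t:\dist(t,Q)\le\ell(Q)\}$. Then
$Q^*\subset V_m$ and $g_m(Q^*)$ has diameter at most $\eta$.
\item We have $E_m\subset V_m$ for all $m$. If $t\in E_{m+1}$ and
$Q\in\cR_m$, then $\dist(t,Q)>\ell(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell=\ell(Q)$. The set $Q^*$ is convex and has diameter less than
$4\ell$. On it, $\rho_m\ge\ell/\kappa-\ell\ge3\ell/(4\kappa)$. By
\eqref{eq:der} and \eqref{eq:kappa}, its image has diameter at most
$16A\kappa/3\le\eta$. This proves (1).

For (2), assume that $E_m\subset V_m$, and take $t\in E_{m+1}$ and
$Q\in\cR_m$. By (1) we have $d(g_m,K)>2\eta$ on $Q^*$, while
$g_m(t)\in K(2\eta)$. So $t\notin Q^*$. Since $Q$ is arbitrary,
$t\in V_{m+1}$, which completes the induction.
\end{proof}

\subsection{Decay of the distance to the boundary}

The following pointwise inequality links the dynamics to
Lemma~\ref{le:exp}.

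\begin{lemma}\label{le:point}
Let $0\le p<n$ and $\epsilon>0$, and let $\cR$ be a family of removed
squares containing $\cR_p\cup\dots\cup\cR_{n-1}$. Then
\[
 \log\frac{\rho_p(t)}{\rho_n(t)}
 \le\frac3\kappa\big((n-p)\epsilon+\Psi_{\epsilon,\cR}(t)\big)
 \qquad\text{for all }t\in E_n .
\]
\end{lemma}

\begin{proof}
Let $p\le m<n$ be such that $\rho_{m+1}(t)<\rho_m(t)$. Choose
$y\notin V_{m+1}$ with $|y-t|=\rho_{m+1}(t)$. Then $y\in V_m$, so $y$ belongs
to a square $Q_m\in\cR_m$. Since $Q_m$ is disjoint from $V_{m+1}$, we have
$\dist(t,Q_m)=\rho_{m+1}(t)$. By \eqref{eq:whitney},
\[
 \rho_m(t)\le|t-y|+\rho_m(y)\le\rho_{m+1}(t)+3\ell(Q_m)/\kappa .
\]
Therefore
\[
 \log\frac{\rho_m(t)}{\rho_{m+1}(t)}\le
 \frac3\kappa\cdot\frac{\ell(Q_m)}{\dist(t,Q_m)} .
\]
By Lemma~\ref{le:far}(2), the last ratio is less than $1$. So either it is
less than $\epsilon$, or it is one of the terms of $\Psi_{\epsilon,\cR}(t)$.
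The squares $Q_m$ are distinct, and we conclude by summing over $m$.
\end{proof}

\begin{proposition}\label{pr:slice}
\begin{enumerate}
\item For almost every $t\in E_\infty$ we have
$n^{-1/2}\log\rho_n(t)\to0$, and hence
$\limsup_n n^{-1/2}\log\|g_n'(t)\|\le0$.
\item With $c_1:=c_0\kappa^2/36$, for all $n\ge1$ and $S>0$,
\[
 \big|\{t\in E_n:\log(\rho_0(t)/\rho_n(t))\ge S\}\big|
 \le2|V_0|\,e^{-c_1S^2/n}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), fix $\theta>0$. For $i\ge0$, let $\cR^i$ be the union of the
families $\cR_m$ with $2^i\le m<2^{i+1}$. Put $\epsilon_i:=\theta2^{-i/2}$ and
$\Psi_i:=\Psi_{\epsilon_i,\cR^i}$. By Lemma~\ref{le:exp},
\[
 \sum_i\int c_0\epsilon_i\Psi_i\le\sum_ia(\cR^i)\le|V_0| ,
\]
so $\epsilon_i\Psi_i\to0$ almost everywhere. Lemma~\ref{le:point} now shows
that, for almost every $t\in E_\infty$ and all large $i$,
\[
 \log\frac{\rho_{2^i}(t)}{\rho_{2^{i+1}}(t)}
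 \le\frac3\kappa\,2^{i/2}\Big(\theta+\frac{\epsilon_i\Psi_i(t)}{\theta}\Big)
 \le\frac{6\theta}{\kappa}\,2^{i/2}.
\]
We sum these inequalities and use that $\rho_n(t)$ is nonincreasing in $n$.
This gives
\[
 \limsup_{n\to\infty}n^{-1/2}\log(1/\rho_n(t))\le21\,\theta/\kappa .
\]
Let $\theta\to0$ along a sequence. Since $\rho_n\le\rho_0$, the first claim
follows, and the second is then a consequence of \eqref{eq:der}.

For (2), let $\cR$ be the family of all removed squares and let
$\epsilon:=\kappa S/(6n)$. By Lemma~\ref{le:point}, the points in question
satisfy $\Psi_{\epsilon,\cR}(t)\ge\kappa S/6$, that is,
$c_0\epsilon\Psi_{\epsilon,\cR}(t)\ge c_1S^2/n$. By Lemma~\ref{le:exp}, the
integral of $\exp(c_0\epsilon\Psi_{\epsilon,\cR})$ over $V_0$ is at most
$2|V_0|$. Markov's inequality completes the proof.
\end{proof}

\section{Lebesgue measure and growth of the derivative}\label{sec:leb}

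We now pass from complex lines to the manifold.

\subsection{Slow expansion almost everywhere}

Fix a countable basis of $\Omega$ formed by open sets with compact closure
in $\Omega$. Let $\cK$ be the countable family of those finite unions of
closures of basis elements which contain no entire curve. By
Lemma~\ref{le:brody}, every compact subset of $\Omega$ without entire curves
lies in the interior of a member of $\cK$.

\begin{proof}[Proof of Theorem~\ref{mthm:slow}]
Suppose that the orbit of $x$ is precompact and that $\omega(x)$ contains no
entire curve. Then there are $\Lambda\in\cK$ and $n_0\ge0$ such that $x$
belongs to
\[
 Y:=\{y: f^n(y)\in\Lambda\text{ for all }n\ge n_0\}.
\]
There are countably many such sets $Y$, so it is enough to prove
\eqref{eq:slow} almost everywhere on each nonempty one.

Consider the confined sequence associated with $\Lambda$, and cover $Y$ by
countably many sets $\vfi(\Delta^k)$, where $\vfi$ is a small chart for
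$f^{n_0}$. Apply Proposition~\ref{pr:slice}(1) to each slice $g_0$ of
$f^{n_0}\circ\vfi$, with $V_0=\inter3\Delta$. The parameters $t$ which
correspond to points of $Y$ belong to $E_\infty$. By Fubini's Theorem, almost
every $z\in\Delta^k\cap\vfi^{-1}(Y)$ satisfies
\[
 \limsup_{n\to\infty}\frac1{\sqrt n}
 \log\big\|\partial_i(f^{n_0+n}\circ\vfi)(z)\big\|\le0,
 \qquad i=1,\dots,k .
\]
Since $\|Df^{n_0+n}(\vfi(z))\|$ is bounded by a constant times the largest of
these $k$ norms, the point $\vfi(z)$ is slowly expanding.
\end{proof}

\begin{remark}[Parameter spaces]
Proposition~\ref{pr:slice} applies to any holomorphic disk of initial
conditions. Let $f_t:\CC^k\to\CC^k$ and $b(t)\in\CC^k$ depend holomorphically
on a parameter $t$ in a plane domain. Apply the proposition, locally in $t$,
to the map $(t,z)\mapsto(t,f_t(z))$ and to the disk $t\mapsto(t,b(t))$. We
get $\|\partial_t f_t^n(b(t))\|\le\exp(o(\sqrt n))$ for almost every $t$ for
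which the orbit of $b(t)$ is bounded.
\end{remark}

\subsection{Gaussian tails}

In the rest of this section, $\Lambda$ is as in Theorem~\ref{mthm:ld} and we
use its associated confined sequence. By Remark~\ref{rmk:conf}, item (1) of
the theorem is a consequence of the next result.

\begin{proposition}\label{pr:tails}
There are $c_2,C_2>0$ such that, for all $n\ge1$ and $S\ge0$,
\[
 \Leb\{x: f^j(x)\in K(2\eta)\text{ for }0\le j<n,\
 \log\|Df^n(x)\|\ge S\}\le C_2e^{-c_2S^2/n}.
\]
\end{proposition}

\begin{proof}
Cover $K(2\eta)$ by finitely many sets $\vfi(\Delta^k)$, where $\vfi$ is a
small chart for the identity. Let $x=\vfi(z)$, with $z\in\Delta^k$, belong to
the set in the statement. For some $i$ we have
$\log\|\partial_i(f^n\circ\vfi)(z)\|\ge S-C$, where $C$ depends only on the
charts. On the slice through $z$ in the $i$th direction, the parameter
$t=z_i$ belongs to $E_n$. By \eqref{eq:der}, and because $\rho_0\ge1$ on
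$\Delta$,
\[
 \log(\rho_0(t)/\rho_n(t))\ge S-C',\qquad C':=C+\log A .
\]
If $S>2C'$, the right hand side is at least $S/2$. The bound then follows
from Proposition~\ref{pr:slice}(2) and Fubini's Theorem, with $c_2=c_1/4$. If
$S\le2C'$, it holds after increasing $C_2$.
\end{proof}

\subsection{Hyperbolic times and Hausdorff dimension}

\begin{proof}[Proof of Theorem~\ref{mthm:ld}(2)]
Cover $K$ by finitely many sets $\psi(B(0,1))$, where $\psi$ is a chart
defined near the closed ball of radius $2$ in $\CC^k$. Fix one such chart,
and put $G_m:=f^m\circ\psi$ and
\[
 F_m:=\{z\in B(0,2): G_j(z)\in K(2\eta)\text{ for }0\le j<m\}.
\]
By Proposition~\ref{pr:tails}, there are $c_3,C_3>0$ such that
\begin{equation}\label{eq:chart}
 \big|\{z\in F_m:\log\|DG_m(z)\|\ge S\}\big|\le C_3e^{-c_3S^2/m}
 \qquad(m\ge1,\ S\ge0).
\end{equation}
Let $x\in B(0,1)$ be such that the orbit of $\psi(x)$ stays in $\Lambda$, and
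hence in $K$, and such that $\chi(\psi(x))\ge\lambda$. Let $r_m>0$ be the
largest $r\le1$ for which the open ball $B(x,r)$ lies in $F_m$.

\emph{Step 1: hyperbolic times.} For $m\ge1$, the map $G_m$ sends $B(x,r_m)$
into $W$. Applying \eqref{eq:schwarz} on complex lines, we get
\begin{equation}\label{eq:ball}
 \|DG_m(z)\|\le\frac{A}{r_m-|z-x|}\qquad\text{for }z\in B(x,r_m).
\end{equation}
Since $G_m(x)\in K$, it follows that $r_{m+1}\ge\alpha r_m$, where
$\alpha:=\min\{1/2,\eta/A\}$. Taking $z=x$ in \eqref{eq:ball}, we also see
that the positive numbers $u_m:=r_me^{\lambda m/2}$ satisfy $\liminf u_m=0$.
So there are infinitely many $m\ge1$ with $u_{m+1}<\min_{j\le m}u_j$. At these
times,
\begin{equation}\label{eq:hyp}
 r_{m+1}<e^{-\lambda/2}r_m\quad\text{and}\quad
 m\le\frac2\lambda\log\frac1{r_{m+1}}\le\frac2\lambda\log\frac1{\alpha r_m}.
\end{equation}

\emph{Step 2: a ball with large derivative.} Fix such a time $m$. Since
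$r_{m+1}<r_m$, there is $y$ with $|y-x|\le r_{m+1}$ and
$d(G_m(y),K)\ge2\eta$. Hence some point $y'$ of the segment from $x$ to $y$
satisfies $\|DG_m(y')\|\ge2\eta/r_m$. Put $\beta:=(1-e^{-\lambda/2})/2$ and
\[
 \Phi(w):=G_m(y'+\beta r_mw),\qquad w\in B(0,1).
\]
By \eqref{eq:hyp}, the ball $B(y',\beta r_m)$ lies in $B(x,(1-\beta)r_m)$. So
\eqref{eq:ball} gives $\|D\Phi\|\le A$, while $\|D\Phi(0)\|\ge2\beta\eta$.

The holomorphic maps $B(0,1)\to W$ with derivative bounded by $A$ form a
normal family, so the norms of their derivatives are equicontinuous at $0$.
Thus there is $\gamma\in(0,1)$, independent of $x$ and $m$, such that
$\|D\Phi\|\ge\beta\eta$ on $B(0,\gamma)$. In other words, $B(x,r_m)$ contains
a ball of radius $\beta\gamma r_m$ which lies in $F_m$ and on which
$\|DG_m\|\ge\eta/r_m$.

\emph{Step 3: counting.} Let $j$ be the integer with
$2^{-j-1}<r_m\le2^{-j}$. It tends to infinity with $m$. For large $j$ we have
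$\log(\eta/r_m)\ge j/2$ and, by \eqref{eq:hyp}, $m\le2j/\lambda$. So the ball
found in Step 2 is contained in
\[
 Z_j:=\bigcup_{1\le m\le2j/\lambda}\{z\in F_m:\log\|DG_m(z)\|\ge j/2\},
\]
and \eqref{eq:chart} gives
$|Z_j|\le(2j/\lambda)\,C_3\,e^{-c_3\lambda j/8}$.

Let $Y_j$ be the set of $x'\in B(0,1)$ such that $B(x',2^{-j})\cap Z_j$
contains a ball of radius $\beta\gamma2^{-j-1}$. We have shown that
$x\in Y_j$ for infinitely many $j$. Take a maximal $2^{1-j}$-separated subset
of $Y_j$. The balls of radius $2^{-j}$ around its points are disjoint, so it
has at most
\[
 C_\lambda\,j\,2^{2kj}\,2^{-c_3\lambda j/8}
\]
elements, for some constant $C_\lambda$. The balls of radius $2^{1-j}$ around
these points cover $Y_j$. Therefore $\limsup_jY_j$ has zero $s$-dimensional
Hausdorff measure for every $s\ge0$ with $s>2k-c_3\lambda/8$. Since $c_3$ does
not depend on $\lambda$, this proves the statement.
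\end{proof}

\section{Frequency of visits and physical measures}\label{sec:freq}

In this section $X$ is compact and $f:X\to X$. We let orbits leave the
compact set, and we restart the construction of Section~\ref{sec:squares}
each time they do so.

Let $O$ be as in Theorem~\ref{mthm:freq}, let $\Lambda:=X\setminus O$ and let
$L:=\max\{1,\sup\|Df\|\}$. If $K=\Lambda\cap f^{-1}(\Lambda)$ is empty, then
$\bar\nu(x,O)\ge1/2$ for all $x$, and the theorem follows from
$\chi\le\log L$. Otherwise, we take the confined sequence associated with
$\Lambda$, and we choose $\kappa$ satisfying \eqref{eq:kappa} and also
$\kappa\le1/(4L)$.

Let $G_0$ be a slice of a small chart for the identity. We put
\[
 G_n:=f^n\circ G_0\quad\text{and}\quad
 \nu_n(t):=\#\{0\le j<n: G_j(t)\notin K\}.
\]
Throughout, we ignore the null set of points lying on the boundary of some
dyadic square.

\subsection{A tree of squares}

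A \emph{cell} is a pair $(Q,m)$, formed by a dyadic square $Q\subset\Delta$
and an integer $m\ge0$, such that $\|G_m'\|\le A/(2\ell(Q))$ on $3Q$. The pair
$(\Delta,0)$ is a cell. Given a cell, we can apply the construction of
Subsection~\ref{sec:domains} to $V_0=\inter3Q$ and $g_0=G_m$, because
$\rho_0\le3\ell(Q)/2$. Then $g_j$ is the restriction of $G_{m+j}$ to $V_j$.

For $t\in Q\cap V_j$, let $Q_j(t)$ be the square of $\cQ(V_j)$ containing $t$.
These squares decrease with $j$, and $Q_0(t)\subset Q$. Let
$\tau(t)\in\{0,1,\dots,\infty\}$ be the first $j$ such that
$g_j(Q_j(t))\not\subset K(2\eta)$. This is well defined: if the condition fails
at all steps before $j$, then $t\in E_j\subset V_j$. In particular,
$t\in E_j$ for every finite $j\le\tau(t)$.

If $\tau=\tau(t)$ is finite, we call
\[
 (Q',m'):=(Q_\tau(t),\ m+\tau+1)
\]
a \emph{child} of $(Q,m)$. All points of $Q'$ have the same squares
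$Q_0,\dots,Q_\tau$ and the same value of $\tau$. So the squares of distinct
children have disjoint interiors.

\begin{lemma}\label{le:child}
Each child $(Q',m')$ is a cell, and $G_{m'-1}(Q')\cap K=\emptyset$.
\end{lemma}

\begin{proof}
On $3Q'$ we have $\rho_\tau\ge(1/\kappa-\sqrt2)\ell(Q')\ge\ell(Q')/(2\kappa)$.
By \eqref{eq:der} and the choice of $\kappa$,
\[
 \|G_{m'}'\|\le L\|g_\tau'\|\le2LA\kappa/\ell(Q')\le A/(2\ell(Q'))
 \quad\text{on }3Q'.
\]
The set $g_\tau(Q')$ contains a point outside $K(2\eta)$, and it has diameter
at most $\eta$ by Lemma~\ref{le:far}(1). So it is disjoint from $K$.
\end{proof}

We say that $(\Delta,0)$ has generation $0$, and that the children of a cell of
generation $i$ have generation $i+1$.

\subsection{A weighted moment estimate}

\begin{proposition}\label{pr:moment}
Let $0<\epsilon\le1$ and $s:=c_0\kappa\epsilon/3$. For all $n\ge0$,
\[
 \int_\Delta\|G_n'\|^s\,40^{-\nu_n}\le20\,A^s\,e^{c_0\epsilon^2n}.
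\]
\end{proposition}

\begin{proof}
Given a cell $(Q,m)$, let $\cR$ be the family of all squares removed in its
construction, and let $\Theta_{Q,m}:=\exp(c_0\epsilon\Psi_{\epsilon,\cR})$.
Since $a(\cR)\le9|Q|$, Lemma~\ref{le:exp} gives
\begin{equation}\label{eq:theta}
 \int_Q\Theta_{Q,m}\le10\,|Q| .
\end{equation}
We have $\rho_0\ge\ell(Q)$ on $Q$. Hence Lemma~\ref{le:point} shows that, for
$t\in Q$ and every finite $j\le\tau(t)$,
\begin{equation}\label{eq:cell}
 \rho_j(t)^{-s}\le\ell(Q)^{-s}\,e^{c_0\epsilon^2j}\,\Theta_{Q,m}(t).
\end{equation}

Define the weight of the cell by
$w(Q,m):=|Q|\,\ell(Q)^{-s}e^{-c_0\epsilon^2m}$, so that $w(\Delta,0)=1$. If
$(Q',m')$ is a child and $t\in Q'$, then $\ell(Q')\ge\kappa\rho_\tau(t)/3$ by
\eqref{eq:whitney}. Moreover $(3/\kappa)^s\le e^{1/e}<2$. Using
\eqref{eq:cell} with $j=\tau<m'-m$ and integrating over $Q'$, we obtain
\[
 w(Q',m')\le2\,\ell(Q)^{-s}e^{-c_0\epsilon^2m}\int_{Q'}\Theta_{Q,m}.
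\]
By \eqref{eq:theta}, the children of a cell have total weight at most $20$
times its own. So the cells of generation $i$ have total weight at most
$20^i$.

Now fix $n$ and $t\in\Delta$. The cells of the tree whose squares contain $t$
form a chain, with strictly increasing times. Let $(Q,m)$ be the last one with
$m\le n$, and let $i$ be its generation. By Lemma~\ref{le:child}, each of the
$i$ passages to a child accounts for a different time $j<n$ with
$G_j(t)\notin K$. Hence $i\le\nu_n(t)$. As the cell is the last one, we also
have $n-m\le\tau(t)$. From \eqref{eq:der} and \eqref{eq:cell} with $j=n-m$ we
get
\[
 \|G_n'(t)\|^s\,40^{-\nu_n(t)}\le A^se^{c_0\epsilon^2n}\cdot
 40^{-i}\,\ell(Q)^{-s}e^{-c_0\epsilon^2m}\,\Theta_{Q,m}(t).
\]
We integrate and sum over all cells, using \eqref{eq:theta}. The integral in
the statement is then at most
$A^se^{c_0\epsilon^2n}\sum_{i\ge0}40^{-i}\cdot10\cdot20^i
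=20A^se^{c_0\epsilon^2n}$.
\end{proof}

\subsection{Proofs of the main statements}

\begin{proof}[Proof of Theorem~\ref{mthm:freq}]
We apply Markov's inequality and the Borel--Cantelli Lemma to
Proposition~\ref{pr:moment}. For almost every $t\in\Delta$ and each rational
$\epsilon\in(0,1]$, we obtain
\[
 s\log\|G_n'(t)\|\le\nu_n(t)\log40+c_0\epsilon^2n+2\log n
 \qquad\text{for all large }n.
\]
With $\delta(t):=\limsup_n\nu_n(t)/n\in[0,1]$, this gives
\[
 \limsup_{n\to\infty}\frac1n\log\|G_n'(t)\|
 \le\frac3{c_0\kappa}\Big(\frac{\delta(t)\log40}{\epsilon}+c_0\epsilon\Big).
\]
Letting $\epsilon\to\sqrt{\delta(t)}$, we bound the left hand side by
$15\sqrt{\delta(t)}/(c_0\kappa)$. A point outside $K$ lies in
$O\cup f^{-1}(O)$, so $\delta(t)\le2\bar\nu(G_0(t),O)$. Finally, we cover $X$
by finitely many small charts and apply Fubini's Theorem in each coordinate
direction, as in the proof of Theorem~\ref{mthm:slow}.
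\end{proof}

\begin{proof}[Proof of Corollary~\ref{mcor:phys}]
Let $x$ satisfy the conclusion of Theorem~\ref{mthm:freq} for each of the
countably many sets $O=X\setminus\Lambda$ with $\Lambda\in\cK$. Suppose that
$\omega^*(x)$ contains no entire curve. Then it lies in the interior of some
$\Lambda\in\cK$. The compact set $X\setminus\inter\Lambda$ is disjoint from
$\omega^*(x)$, so it is covered by finitely many open sets which are visited
with zero frequency. Thus $\bar\nu(x,X\setminus\Lambda)=0$, and so
$\chi(x)\le0$. The second assertion follows because $\omega^*(x)=\supp\mu$ on
$B(\mu)$.
\end{proof}

\section{An example with optimal growth}\label{sec:example}

To prove Theorem~\ref{mthm:sharp}, we reproduce the iterates of a Latt\`es map
using only uniformly bounded maps of a disk. One iterate will take about $N$
steps and lose a set of measure about $1/N$.

\subsection{A Latt\`es map}

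We identify $\PP^1$ with the unit sphere, with spherical distance $\sigma$. The
rotations around the axis through $\pm1$ form the one-parameter group
\[
 R_\theta(z)=\frac{z-i\tan(\theta/2)}{1-iz\tan(\theta/2)} .
\]
Let $T(z):=R_{\pi/2}(z^2)=(z^2-i)/(1-iz^2)$. We have
$T'(z)=4z/(1-iz^2)^2$ and $T(z)^4-1=-8iz^2(z^4-1)/(1-iz^2)^4$, so that
\begin{equation}\label{eq:lattes}
 \frac{T'(z)^2}{T(z)^4-1}=\frac{2i}{z^4-1}.
\end{equation}
Since $T$ has degree two, it preserves the probability measure $\mu$ whose
Euclidean density is proportional to $|z^4-1|^{-1}$. With respect to spherical
area, the density of $\mu$ is at most $C/\sigma(z,\{\pm1,\pm i\})$. Here and
below, $C$ denotes absolute constants.

The arc $\gamma(\theta):=R_{\pi/2-\theta}(\infty)$, $0\le\theta\le\pi/2$, is a
unit speed geodesic from $i$ to $\infty$. Its distance to $\{\pm1,-i\}$ is at
least $\pi/2$. The set $\{|z|>M\}$ lies within spherical distance $2/M$ of
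$\infty$, and the rotations are isometries. Hence
\begin{equation}\label{eq:hole}
 |R_\theta(z^2)|>M\implies\sigma(T(z),\gamma(\theta))<2/M .
\end{equation}

\subsection{One iterate in bounded steps}

\begin{lemma}\label{le:block}
Let $N=2^p$ with $p\ge0$. There are a list of at most $10N$ holomorphic maps
$D(0,2)\to D(0,6)$ and a set $H_N\subset\PP^1$ with $\mu(H_N)\le C/N$, with the
following property. The maps are rational and their composition is
$\zeta\mapsto T(N\zeta)/N$. If $|z|\le N$ and $T(z)\notin H_N$, then all the
successive images of $z/N$ lie in the closed unit disk.
\end{lemma}

\begin{proof}
For $0\le l\le p$ put $M_l:=2^{p+l}$ and $\theta_l:=4^{-l}\pi/2$, and put
$\theta_{p+1}:=0$. The first map is $\zeta\mapsto\zeta^2$, which sends $z/N$ to
$z^2/M_p$. Then, for $l=p,p-1,\dots,0$, we apply $4\cdot2^{p-l}$ times the map
\[
 \zeta\mapsto\frac{R_\vartheta(M_l\zeta)}{M_l}
 =\frac{\zeta-iM_l^{-1}\tan(\vartheta/2)}{1-iM_l\zeta\tan(\vartheta/2)},
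 \qquad \vartheta:=\frac{\theta_l-\theta_{l+1}}{4\cdot2^{p-l}},
\]
and we follow this by $\zeta\mapsto2\zeta$ if $l>0$. Since
$\vartheta\le\pi/(8M_l)$, we have $\tan(\vartheta/2)\le1/(4M_l)$. So all these
maps send $D(0,2)$ into $D(0,6)$. Their number is at most
$1+p+8\cdot2^p\le10N$.

Each successive image of $z/N$ has the form $R_\theta(z^2)/M_l$ with
$\theta\in[\theta_{l+1},\theta_l]$, and the last one is $T(z)/N$. Let $H^l$ be
the $2/M_l$-neighborhood of $\gamma([\theta_{l+1},\theta_l])$, and let
$H_N:=\bigcup_lH^l$. By \eqref{eq:hole}, all the images lie in the closed unit
disk when $T(z)\notin H_N$.

It remains to bound $\mu(H_N)$. If $l\le p-4$, then $2/M_l\le4^{-l}/8$, so
$H^l$ is at distance at least $4^{-l}/4$ from $\{\pm1,\pm i\}$. Its spherical
area is at most $C4^{-l}/M_l$, and therefore $\mu(H^l)\le C/M_l$. If
$l\ge p-3$, then $H^l$ lies in a ball of radius $C4^{-p}$ around $i$, and so
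$\mu(H^l)\le C4^{-p}$. Summing over $l$ gives $\mu(H_N)\le C/N$.
\end{proof}

\subsection{The sequence of maps}

\begin{proof}[Proof of Theorem~\ref{mthm:sharp}]
Fix a large integer $b$. We shall choose powers of two $J_1<J_2<\cdots$, and
we set $N_l:=2^{b+l}J_l$ and $I_l:=J_1+\dots+J_l$, with $I_0=0$.

The sequence $(f_n)$ is divided into stages. Stage $l$ starts with the
contraction $\zeta\mapsto(N_{l-1}/N_l)\zeta$, which is omitted if $l=1$. It
continues with $J_l$ repetitions of the list of Lemma~\ref{le:block} for
$N=N_l$. Let $n_l$ be the number of maps in the first $l$ stages, with
$n_0=0$. Then
\[
 g_{n_l}(z/N_1)=T^{I_l}(z)/N_l .
\]
We choose $J_l$ inductively, so large that $n_{l-1}+1\le J_l$, that
$\log N_l+\log l\le J_l/20$, and that
\[
 a_n\le l^{-1}\,2^{-(b+l)/2}\sqrt n\qquad\text{for all }n\ge J_l .
\]
Then $J_l\le n_l\le11\cdot2^{b+l}J_l^2$, and so $a_{n_l}\le4J_l/l$.

Let $Y$ be the set of $z$ such that $|z|\le N_1$ and $T^j(z)\notin H_{N_l}$
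whenever $I_{l-1}<j\le I_l$. By Lemma~\ref{le:block}, the orbit of $z/N_1$ stays
in the closed unit disk for every $z\in Y$. By the invariance of $\mu$,
\[
 \mu(\PP^1\setminus Y)\le\frac{C}{N_1^2}+\sum_{l\ge1}\frac{CJ_l}{N_l}
 \le C2^{-b},
\]
which is less than $1$ if $b$ is large. So $Y$ has positive area.

Finally, \eqref{eq:lattes} gives
\[
 |(T^{I_l})'(z)|^2=2^{I_l}\,\frac{|T^{I_l}(z)^4-1|}{|z^4-1|}.
\]
We have $\mu\{|z^4-1|<r\}\le Cr$. By invariance and the Borel--Cantelli Lemma,
almost every $z$ satisfies $|T^{I_l}(z)^4-1|\ge l^{-2}$ for all large $l$.
Hence, for almost every $z\in Y$ and all large $l$,
\[
 \log|g_{n_l}'(z/N_1)|\ge\frac{\log2}{2}J_l-\log N_l-\log l
 -\frac12\log|z^4-1|\ge\frac{J_l}4\ge\frac{l}{16}\,a_{n_l}.
\]
This completes the proof.
\end{proof}

\end{document}
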